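\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem*{prop}{Proposition}
\def\ve{\varepsilon}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\newcommand{\newpart}[1]{\setcounter{section}{#1}\setcounter{equation}{0}\medskip{\bf #1.}}
\numberwithin{equation}{section}

\begin{document}

\title{The Bombieri--Vinogradov theorem in short intervals beyond the Riemann Hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\newpart{1}
A density theorem for Dirichlet $L$-functions is a substitute for the Generalized Riemann Hypothesis (GRH). To bound the gaps between the primes of an arithmetic progression, or its least prime, one inserts an estimate for the number of zeros, such as the log-free estimates of Pintz \cite{Pin}, into the explicit formula and adds the terms in absolute value. Even if every zero lies on the critical line, this leaves an error of size $x^{1/2}$. So primes $p\equiv a \pmod q$ near $x$ can be found in this way only in intervals longer than $\varphi(q)x^{1/2}$. A proof of GRH, based on a construction of Alp\"oge, has recently been announced (see Liu \cite{Liu}). It would supersede the density theorems, but it does not move this square-root barrier.

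The barrier has been passed on average over the moduli, under restrictions of various kinds. Bombieri, Friedlander and Iwaniec \cite{BFI} keep the residue class fixed. Zhang \cite{Zha} and Polymath \cite{Pol} restrict both the classes and the prime factors of the moduli. Maynard \cite{May} allows arbitrary classes, but he needs a divisor of $q$ in a prescribed range and then obtains either a weak error term or a lower bound. None of these results reaches the worst residue class to a prime modulus.

We show that for short intervals of suitable length the Bombieri--Vinogradov theorem holds beyond the barrier in its original form: for all moduli, with the maximum over the residue classes, and with an arbitrary logarithmic saving.

\newpart{2}
Let $h=x^\theta$, $I=(x,x+h]$ and
\begin{equation}
E(q)=\max_{(a,q)=1}\Bigl|\psi(x+h;q,a)-\psi(x;q,a)-\frac h{\varphi(q)}\Bigr|.
\end{equation}
The question is for which $Q$ we have, for every $A>0$,
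\begin{equation}\label{BV}
\sum_{q\le Q}E(q)\ll_A h(\log x)^{-A}.
\end{equation}
GRH gives $E(q)\ll x^{1/2}\log^2x$, and hence \eqref{BV} with
\begin{equation}\label{level}
Q=x^{\theta-1/2}(\log x)^{-B},\qquad B=B(A).
\end{equation}
This level was reached unconditionally by Huxley and Iwaniec \cite{HI} for $\theta>3/4$, and by Perelli, Pintz and Salerno \cite{PPS} for $\theta>3/5$. To our knowledge the exponent $\theta-1/2$ has not been exceeded for any $\theta$, even on GRH. Our main result, which is unconditional, is the following.

\begin{theorem}\label{th1}
Let $3/5<\theta<20/33$. There is a $\delta>0$ such that \eqref{BV} holds for every $A>0$ with
\begin{equation}
Q=x^{\theta-1/2+\delta}.
\end{equation}
The same $\delta$ can be used for all $\theta$ in a closed subinterval.
\end{theorem}

\begin{corollary}\label{cor1}
Let $1/10<\kappa<7/66$ and $Q=x^\kappa$. There is a $\delta>0$ such that, with $h=Qx^{1/2-\delta}$, all but $O_A(Q(\log x)^{-A})$ of the moduli $Q<q\le 2Q$ satisfy
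\begin{equation}
\psi(x+h;q,a)-\psi(x;q,a)=\frac h{\varphi(q)}\bigl(1+O((\log x)^{-A})\bigr)
\end{equation}
for every $a$ coprime to $q$. In particular, for almost all primes $q\in(Q,2Q]$, every reduced class mod $q$ contains a prime in $(x,\,x+qx^{1/2-\delta}]$.
\end{corollary}

The corollary follows at once by taking $\theta$ slightly below $1/2+\kappa$. For somewhat shorter intervals we still obtain a lower bound of the right order. Here we assume GRH, which serves only to handle the moduli below the barrier and the main term.

\begin{theorem}\label{th2}
Assume GRH and let $7/12\le\theta\le3/5$. There is a $\delta>0$ such that, for $Q\le x^{\theta-1/2+\delta}$, all but $O(Qx^{-\delta/5})$ of the moduli $Q/2<q\le Q$ satisfy
\begin{equation}
\min_{(a,q)=1}\bigl(\pi(x+h;q,a)-\pi(x;q,a)\bigr)\ge\frac{h}{4\varphi(q)\log x}.
\end{equation}
\end{theorem}

We remark that the ranges of $\theta$ are narrow, that $\delta$ is small and has not been computed, and that the interval $I$ is the same for all moduli. The case $\theta=1$ remains open.

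Both theorems rest on a bilinear estimate which holds in a wider range. Put $\sigma=\theta-1/2$, and for an arithmetic function $\gamma$ let
\begin{equation}
E^*(\gamma;s)=\max_{(a,s)=1}\Bigl|\frac1{\varphi(s)}\sumstar_{\chi\bmod s}\overline\chi(a)\sum_{n\in I}\gamma(n)\chi(n)\Bigr|,
\end{equation}
the sum being over primitive characters. For prime $s$ this is the usual discrepancy. We write $s\sim S$ for $S<s\le2S$.

\begin{theorem}\label{th3}
Let $1/2<\theta<20/33$ and $0<\sigma'<\sigma$, let $\delta>0$ be sufficiently small, and let $x^{\sigma-\delta}\le S\le x^{\sigma+\delta}$. Let $\alpha_m$, $\beta_n$ be supported on $m\asymp M$, $n\asymp N$, and be $O_\ve(x^\ve)$ for every $\ve>0$. If $MN\asymp x$ and $M,N\gg x^{1/2-\sigma'}$, then
\begin{equation}
\sum_{s\sim S}E^*(\alpha*\beta;s)\ll hx^{-\delta/2}.
\end{equation}
\end{theorem}

The starting point is to regard the condition $n\in I$ as a congruence to an archimedean modulus of size $T=x/h$, with the same residue class for all $s$. This modulus can act as the outer factor in Zhang's dispersion argument, so $s$ need not be factored. (Matom\"aki and Shao \cite{MS} also localize the strip $mn\in I$ and apply Cauchy's inequality twice, for polynomial phases.) One obtains Theorem~\ref{th3} in this way when $T>S^4$, that is, for $\theta<3/5$. This corresponds exactly to the condition $Q_1^7Q_2^{12}<x^4$ in Maynard's version of Zhang's estimate \cite{May}.

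The decomposition of the primes, however, requires $\theta>3/5$. The main new step makes the two ranges overlap. The archimedean modulus leaves an oscillating factor in the dual sum, and we show that it saves a further $S^{1/7}$ against arbitrary coefficients. This is done in Section~4. The trilinear estimate of Section~5 is modelled on \cite{FrI}, \cite{Pol} and \cite{May}, with Parseval's identity in place of Deligne's theorems. Section~6 uses Harman's sieve \cite{Har}.

\newpart{3}
We fix $\theta$ and $\sigma'$ first, and then take $\delta$ small in terms of them. We write $X\lesssim Y$ for $X\ll x^{C\delta}Y$ with an absolute constant $C$, and $X\approx Y$ for $X\lesssim Y\lesssim X$. The letter $c$ denotes positive constants that may depend on $\theta$ and $\sigma'$ but \emph{not on $\delta$}. Thus a bound $\lesssim x^{-c}$ is a true power saving, and factors $x^\ve$ or dyadic subdivisions cost nothing. Terms that are $O(x^{-100})$ are called negligible. Throughout,
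\begin{equation}
x^{\sigma-\delta}\le S\le x^{\sigma+\delta},\qquad T=x/h=x^{1/2-\sigma},\qquad ST\approx x^{1/2}.
\end{equation}

For suitable $a_s$ coprime to $s$ and $|\zeta_s|=1$ we have $\sum_{s\sim S}E^*(\gamma;s)=\sum_{n\in I}\gamma(n)f(n)$, where
\begin{equation}
f=\sum_{s\sim S}f_s,\qquad f_s(n)=\frac{\zeta_s}{\varphi(s)}\sumstar_{\chi\bmod s}\overline\chi(a_s)\chi(n).
\end{equation}
All estimates below are uniform in $a_s$ and $\zeta_s$. The identity
\begin{equation}\label{prim}
\sumstar_{\chi\bmod s}\overline\chi(a)\chi(n)=\sum_{d\mid(s,\,n-a)}\mu(s/d)\varphi(d)\qquad((an,s)=1)
\end{equation}
gives $\sum_{n\bmod s}|f_s(n)|\ll x^\ve$, and $f_s$ has mean value zero. So for every interval $J$ and every $m$,
\begin{equation}\label{triv}
\sum_{n\in J}|f(n)|\ll x^\ve(|J|+S),\qquad \sum_{n\in J}f(mn)\ll x^\ve S.
\end{equation}

\begin{lemma}\label{fourier}
Let $\mathcal R_s$ be the set of reduced fractions mod $1$ with denominator $s$. For all integers $m,n$,
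\begin{equation}
f_s(mn)=S^{-3/2}\sum_{\xi,\eta\in\mathcal R_s}\Gamma_s(\xi,\eta)e(\xi m+\eta n),\qquad \Gamma_s(\xi,\eta)\ll x^\ve.
\end{equation}
\end{lemma}

\begin{proof}
Expand $\chi(m)$ and $\chi(n)$ by Gauss sums. It suffices to show that $\sum^*_\chi\tau(\chi)^2\overline\chi(u)\ll s^{3/2+\ve}$ for $(u,s)=1$. This sum factors into sums of the same kind to the prime powers $p^k\,\|\,s$. Modulo $p^k$ the sum over all characters is $\varphi(p^k)$ times a Kloosterman sum. The imprimitive characters contribute $1$ if $k=1$, and $0$ otherwise. Weil's bound completes the proof.
\end{proof}

The next lemma is the method of stationary phase (\cite{Hor}, Theorems 7.7.1 and 7.7.5).

\begin{lemma}\label{phase}
Let $\omega,\omega_i$ range over a bounded set of smooth functions supported in a fixed compact subset of $(0,\infty)$, and let $A>0$.

{\rm(i)} Put $K(Y,Z)=\int\omega(t)e(Y/t+Zt)\,dt$. Then $K\ll(|Y|+|Z|)^{-A}$ unless $Z/Y$ lies in a certain fixed compact subset of $(0,\infty)$. In the latter case, for $Y\ge1$,
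\begin{equation}\label{stat}
K(Y,Z)=Y^{-1/2}\omega^*(Z/Y)\,e(2\sqrt{YZ})+O(Y^{-3/2}),
\end{equation}
where $\omega^*(t)=2^{-1/2}e(1/8)\,t^{-3/4}\omega(t^{-1/2})$.

{\rm(ii)} For $r\asymp1$ and nonzero real $\lambda_i$ put
\[
\mathcal J=\iint_{t_1t_2t_3=r}\ \prod_{i=1}^3\omega_i(t_i)e(-\lambda_it_i)\,\frac{dt_1\,dt_2}{t_1t_2}.
\]
Then $\mathcal J\ll(\max|\lambda_i|)^{-A}$ unless the $\lambda_i$ have the same sign and the same order of magnitude. If they are positive and of the same order, and $\lambda=(r\lambda_1\lambda_2\lambda_3)^{1/3}\ge1$, then with an absolute constant $C_0$
\begin{equation}\label{stat3}
\mathcal J=C_0\lambda^{-1}e(-3\lambda)\prod_{i=1}^3\omega_i(\lambda/\lambda_i)+O(\lambda^{-2}).
\end{equation}
\end{lemma}

We need three known results on exponential sums. The first is van der Corput's (\cite{Tit}, Theorem 5.11). The second is the double large sieve of Bombieri and Iwaniec, in the form of \cite{FoI}, Proposition~1. The third is Lemma~1 of \cite{FoI}.

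\begin{lemma}\label{sums}
{\rm(i)} If $g$ is real and $|g'''|\asymp\lambda$ on an interval $J$ with $|J|\ge1$, then $\sum_{n\in J}e(g(n))\ll|J|\lambda^{1/6}+|J|^{1/2}\lambda^{-1/6}$.

{\rm(ii)} For finite real sequences with $|x_i|\le X$, $|y_j|\le Y$,
\[
\Bigl|\sum_{i,j}e(x_iy_j)\Bigr|^2\ll(1+XY)\,\#\{|x_i-x_{i'}|\le Y^{-1}\}\,\#\{|y_j-y_{j'}|\le X^{-1}\}.
\]

{\rm(iii)} The number of $m,m'\sim M$ and $n,n'\sim N$ with $|n/n'-(m'/m)^{1/3}|\le\Delta$ is $\ll MN\log(2+MN)+\Delta M^2N^2$.
\end{lemma}

Finally we quote the combinatorial Lemma 3.1 of \cite{Pol}.

\begin{lemma}\label{comb}
Let $1/10<\sigma'<1/2$, and let $t_1,\dots,t_n\ge0$ have sum $1$. Then one of the following holds:

{\rm(a)} some $t_i\ge1/2+\sigma'$;

{\rm(b)} some subsum lies in $(1/2-\sigma',1/2+\sigma')$;

{\rm(c)} three of the $t_i$ lie in $[2\sigma',1/2-\sigma']$, and any two of these three have sum $\ge1/2+\sigma'$.
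\end{lemma}

\subsubsection*{Proof of Theorem~\ref{th3}}

\newpart{4}
We may suppose $M\ge N$. Put $U=x^{-\delta}M/T$ and $V=x^{-\delta}N/T$, so that
\begin{equation}
UV\approx S^2,\qquad S\lesssim U\lesssim S^2,\qquad V\gtrsim x^{\sigma-\sigma'}.
\end{equation}
The hypothesis $\theta<20/33$ means $\sigma<7/66$, that is,
\begin{equation}\label{Xi}
\Xi:=S^{26/7}/T\lesssim x^{-c}.
\end{equation}

\emph{Reduction to a sum over four moduli.} Fix an even Schwartz function $\Omega\ge0$ with $\int\Omega=1$ and $\widehat\Omega$ supported in $[-1,1]$. For real $m_0,n_0$ write $\Omega_m=\Omega((m-m_0)/U)$, $\Omega'_n=\Omega((n-n_0)/V)$ and
\[
\mathcal B(m_0,n_0)=\sum_{m,n}\alpha_m\beta_nf(mn)\Omega_m\Omega'_n.
\]
For $m\asymp M$, $n\asymp N$ the integral $(UV)^{-1}\iint_{m_0n_0\in I}\Omega_m\Omega'_n\,dm_0\,dn_0$ lies in $[0,1]$. Since $UN+VM\ll hx^{-\delta}$, it differs negligibly from $\mathbf 1_I(mn)$ unless $mn$ is within $hx^{-3\delta/4}$ of an endpoint of $I$. Hence, by \eqref{triv},
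\[
\sum_{mn\in I}\alpha_m\beta_nf(mn)=\frac1{UV}\iint_{m_0n_0\in I}\mathcal B\,dm_0\,dn_0+O(hx^{-\delta/2}).
\]
Only $n_0\asymp N$ contributes more than a negligible amount.

Let $X$ be the matrix $\bigl((\Omega_m\Omega'_n)^{1/2}f(mn)\bigr)_{m,n\in\mathbb Z}$. Then $\mathcal B\lesssim(UV)^{1/2}\|X\|$, and the operator norm satisfies $\|X\|^4\le\operatorname{tr}(XX^*)^2=G(m_0,n_0)$, where
\[
G(m_0,n_0)=\sum_{m,m',n,n'}\Omega_m\Omega_{m'}\Omega'_n\Omega'_{n'}\,f(mn)\overline{f(mn')}\,\overline{f(m'n)}f(m'n').
\]
Put $z=m_0n_0$ and $n_0=Nt$. By H\"older's inequality it suffices to prove that, for $z\in I$ and a suitable fixed $\omega\ge0$ as in Lemma~\ref{phase},
\begin{equation}\label{goal}
\mathcal S:=(UV)^{-2}\int\omega(t)\,G\bigl(z/(Nt),Nt\bigr)\,dt\lesssim x^{-c}.
\end{equation}

We expand the four factors $f$, in the order written, by Lemma~\ref{fourier}. This introduces moduli $\mathbf s=(s_1,s_2,s_3,s_4)$ and frequencies $\xi_i,\eta_i\in\mathcal R_{s_i}$. Define $y_i,w_i\in(-1/2,1/2]$ and integers $u_i,v_i$ by the following congruences mod $1$:
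\begin{align*}
y_1&=\frac{u_1}{s_1s_2}\equiv\xi_1-\xi_2,& y_2&=\frac{u_2}{s_3s_4}\equiv\xi_3-\xi_4,\\
w_1&=\frac{v_1}{s_1s_3}\equiv\eta_1-\eta_3,& w_2&=\frac{v_2}{s_2s_4}\equiv\eta_2-\eta_4.
\end{align*}
Put $y=y_1-y_2$, $w=w_1-w_2$, $Y=yz/N$ and $Z=wN$. Poisson summation in $m,m',n,n'$ gives
\begin{equation}\label{dual}
\mathcal S=S^{-6}\sum_{\mathbf s}\sum_{\xi_i,\eta_i}\Gamma_1\overline{\Gamma_2}\,\overline{\Gamma_3}\Gamma_4\,\widehat\Omega(Uy_1)\widehat\Omega(Uy_2)\widehat\Omega(Vw_1)\widehat\Omega(Vw_2)\,K(Y,Z),
\end{equation}
where $\Gamma_i=\Gamma_{s_i}(\xi_i,\eta_i)$. In this sum
\[
|u_i|\le H:=4S^2/U\approx V,\qquad |v_i|\le4S^2/V\approx U,\qquad Y\lesssim T.
\]

Let $g_{ij}=(s_i,s_j)$. Let $r_{ij}(u)=g_{ij}$ if $g_{ij}\mid u$, and $r_{ij}(u)=0$ otherwise. A given $u_1$ arises from at most $r_{12}(u_1)$ pairs $\xi_1,\xi_2$, and similarly for $u_2,v_1,v_2$. So, for fixed $\mathbf s$ and $\xi_i$, the sum over the $\eta_i$ has the form
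\begin{equation}\label{bil}
\sum_{v_1,v_2}\mathbf a(v_1)\mathbf b(v_2)K(Y,Z),\qquad \mathbf a(v_1)\lesssim r_{13}(v_1),\quad \mathbf b(v_2)\lesssim r_{24}(v_2).
\end{equation}
Since $\sum_{s'\sim S}(s,s')\ll Sx^\ve$, we have
\begin{equation}\label{gcd}
\sum_{\mathbf s}(\text{a product of at most three of }g_{12},g_{13},g_{24},g_{34})\lesssim S^4.
\end{equation}

\emph{The terms with $|Y|\le x^{1/20}$.} By Lemma~\ref{phase} we may suppose $Z\ll x^{1/20}$, and we use $K\ll1$. We have $y\ll x^{-9/20}$ and $S^4\lesssim x^{14/33}$, which forces $y=0$. Also $w\ll x^{1/20}/T=o(S^{-2})$, so $v_1$ determines $v_2$.

If $u_1=u_2=0$, then $s_1=s_2$ and $s_3=s_4$, because the fractions are reduced, and consequently $v_1=v_2$. There are $O(S^2)$ choices of the $\xi_i$. So these terms contribute
\[
\lesssim S^{-4}\sum_{s_1,s_3}\ \sum_{v\lesssim U}r_{13}(v)^2\lesssim US^{-2}\approx V^{-1}.
\]

Otherwise $u_1s_3s_4=u_2s_1s_2\ne0$. Write $u_2=g_{34}u'$, so that $g_{34}\le H/|u'|$ and $u_1(s_3/g_{34})s_4=u's_1s_2$. Given $u',s_1,s_2$, the divisor bound leaves $\lesssim1$ choices for $u_1,u_2,s_3,s_4$. So the number of choices of $\mathbf s$ and the $\xi_i$ is $\lesssim\sum_{u',s_1,s_2}g_{12}H/|u'|\lesssim VS^2$. The sum \eqref{bil} is $\lesssim Ug_{24}\lesssim US$. These terms therefore contribute $\lesssim S^{-1}$.

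\emph{The terms with $F<Y\le2F$, where $x^{1/20}\le F\lesssim T$.} Negative $Y$ are treated in the same way, since $K(-Y,-Z)=\overline{K(Y,Z)}$. Put
\[
\Delta=F/T\lesssim1,\qquad W=FS^2/N\approx\Delta U,\qquad R=S^2T^{-1/2},
\]
and note that $RS^{-1/7}=\Xi^{1/2}$. By Lemma~\ref{phase} we may suppose $Z\asymp F$, and then $K\ll F^{-1/2}$. Given $u_1$, the integer $u_2$ lies in an interval of length $\lesssim\Delta V$. Given $v_1$, the integer $v_2$ lies in an interval of length $\ll W$. So a fixed $\mathbf s$ contributes
\begin{equation}\label{fixed}
\lesssim S^{-6}F^{-1/2}(V+g_{12})(\Delta V+g_{34})\,U(\Delta U+g_{24}).
\end{equation}
By \eqref{gcd} the total is
\begin{equation}\label{trivF}
\lesssim F^{-1/2}(1+\Delta V)(1+\Delta U)\lesssim F^{-1/2}+\Delta^{1/2}R.
\end{equation}
This proves the theorem for $\theta<3/5$. In general it is $\lesssim x^{-1/40}+\Xi^{1/2}$ when $\Delta\le S^{-2/7}$. So we assume from now on that $\Delta>S^{-2/7}$.

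We insert \eqref{stat}. Its error term contributes $F^{-1}$ times the bound \eqref{trivF}, which is again $\lesssim x^{-1/40}+\Xi^{1/2}$. It remains to save a factor $S^{1/7}$ from the oscillation of $e(2\sqrt{zyw})$.

Let $c_0$ be a small constant and $1\le L_1,L_2\le c_0W$. Cut the range of $v_i$ into intervals $J_i$ of length $L_i$. Call a box $J_1\times J_2$ admissible if it meets the support of $\omega^*(Z/Y)$ for some $Y\in[F,2F]$. Throughout an admissible box $w\asymp W/S^2$. Each $J_1$ belongs to $O(W/L_2)$ admissible boxes, and each $J_2$ to $O(W/L_1)$. On each box we expand $\omega^*(Z/Y)$ as a Fourier integral. This separates $v_1$ from $v_2$, because $Z$ is linear in them. Hence the main term of \eqref{bil} is
\begin{equation}\label{boxes}
\ll F^{-1/2}\sum_{J_1\times J_2}\|\mathbf a\|_{J_1}\|\mathbf b\|_{J_2}\|\mathcal M\|,\qquad
\mathcal M=\bigl(e(2\sqrt{zyw})\bigr)_{v_1\in J_1,\,v_2\in J_2}.
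\end{equation}
Here the sum is over admissible boxes, and $\|\cdot\|_J$ is the $\ell^2$-norm on $J$.

\emph{Case 1: $U\ge S^{10/7}$.} Take $L_1=[c_0W]$ and $L_2=L=[S^{2/7}]$. The entry of $\mathcal M^*\mathcal M$ at $(v_2,v_2+d)$, $d\ne0$, is an exponential sum over $v_1\in J_1$ whose phase has third derivative of size $\asymp F|d|W^{-4}$. Bounding the norm by the largest row sum and using Lemma~\ref{sums}(i), we get
\[
\|\mathcal M\|^2\ll WL\,\mathcal G^2,\qquad \mathcal G^2=\frac1L+\Bigl(\frac{FL}{W^4}\Bigr)^{1/6}+\Bigl(\frac W{FL}\Bigr)^{1/6}.
\]
By Cauchy's inequality,
\[
\sum_{J_1\times J_2}\|\mathbf a\|_{J_1}\|\mathbf b\|_{J_2}\lesssim(W/L)^{1/2}\,U(g_{13}g_{24})^{1/2}.
\]
There are $\lesssim(V+g_{12})(V+g_{34})$ choices of the $\xi_i$, and $(g_{13}g_{24})^{1/2}\le g_{13}+g_{24}$. So by \eqref{gcd} the contribution to $\mathcal S$ is $\lesssim S^{-2}V^2F^{-1/2}WU\mathcal G\approx\Delta^{1/2}R\,\mathcal G$. Now $F=\Delta T$, $W\approx\Delta U$ and $S^{10/7}\le U\lesssim S^2$, so this is
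\begin{equation}\label{case1}
\lesssim S^{13/7}T^{-1/2}+S^{65/42}T^{-5/12}+S^{15/7}T^{-7/12}\lesssim\Xi^{5/12}.
\end{equation}

\emph{Case 2: $U<S^{10/7}$.} Here we also exploit the average over $y$. Take $L_1=L_2=L=[S^{4/7}]$, and note that $V\gtrsim L$ and $W\gtrsim S^{5/7}$.

We first remove the $O(S^{4-1/7})$ quadruples $\mathbf s$ for which one of the four $g_{ij}$ exceeds $S^{1/7}$. The bound \eqref{fixed} is
\[
\lesssim S^{-4}R\,(1+g_{12}/L)(1+g_{34}/L)(1+g_{24}/L),
\]
so by \eqref{gcd} these quadruples contribute $\lesssim R(S^{-1/7}+L^{-1})\lesssim\Xi^{1/2}$.

For the remaining $\mathbf s$ we have $\|\mathbf a\|_{J_1}\|\mathbf b\|_{J_2}\lesssim L(g_{13}g_{24})^{1/2}$, and there are $\lesssim UW/L^2$ admissible boxes. By \eqref{boxes} and H\"older's inequality their contribution is
\begin{equation}\label{holder}
\lesssim S^{-6}F^{-1/2}\Sigma_1^{3/4}\Sigma_2^{1/4},\qquad \Sigma_2=\sum_{\mathbf s}\sum_{u_1,u_2}\sum_{J_1\times J_2}\|\mathcal M\|^4.
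\end{equation}
Here $u_1,u_2$ run over all integers with $|u_i|\le H$ and $F<Y\le2F$, and
\begin{align*}
\Sigma_1&=\sum_{\mathbf s}\sum_{u_1,u_2}\sum_{J_1\times J_2}\bigl(r_{12}(u_1)r_{34}(u_2)L\bigr)^{4/3}(g_{13}g_{24})^{2/3}\\
&\lesssim V^2UWL^{-2/3}\sum_{\mathbf s}(g_{12}g_{34})^{1/3}(g_{13}g_{24})^{2/3}\lesssim\Delta S^8L^{-2/3}.
\end{align*}
In the last step we bounded the summand by $g_{12}g_{34}+g_{13}g_{24}$.

For $\Sigma_2$ we use
\[
\|\mathcal M\|^4\le\operatorname{tr}(\mathcal M\mathcal M^*)^2=\sum_{|d_1|,|d_2|\le L}\ \sum_{v_i,\,v_i+d_i\in J_i}e\bigl(2\sqrt{zy}\,D(w)\bigr),
\]
where, with $e_1=d_1/(s_1s_3)$ and $e_2=d_2/(s_2s_4)$,
\[
D(w)=\sqrt w-\sqrt{w+e_1}-\sqrt{w-e_2}+\sqrt{w+e_1-e_2}.
\]
The terms with $d_1d_2=0$ contribute $\lesssim LS^8$ to $\Sigma_2$.

Now fix $d_1,d_2\ne0$. For $w\asymp W/S^2$ we have $|D(w)|\asymp|e_1e_2|w^{-3/2}$ and $|D'(w)|\asymp|D(w)|/w$. The phase has size
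\[
P=F|d_1d_2|W^{-2}\approx\frac{T|d_1d_2|}{\Delta U^2},
\]
and $P\ge1$ by \eqref{Xi}. For fixed $\mathbf s$ we apply Lemma~\ref{sums}(ii), with $(u_1,u_2)$ as one variable and with $(v_1,v_2)$, running through all admissible boxes, as the other. The close pairs satisfy $y-y'\ll y/P\lesssim1/(UP)$ and $w-w'\ll w/P\lesssim1/(VP)$. So the double sum is
\[
\lesssim\bigl(P\cdot V^2\nu(\mathbf s)\cdot U^2\nu'(\mathbf s)\bigr)^{1/2},
\]
where $\nu(\mathbf s)$ and $\nu'(\mathbf s)$ count, respectively, the integer solutions of
\begin{align*}
u_1s_3s_4-u_2s_1s_2&\lesssim VS^2/P,\qquad u_i\lesssim V,\\
v_1s_2s_4-v_2s_1s_3&\lesssim US^2/P,\qquad v_i\lesssim U.
\end{align*}
For each $\mathbf s$ there are $\lesssim1+V/P$ solutions with $u_1u_2=0$. To count the others, summed over $\mathbf s$, choose $u_1,s_3,s_4$, then the nonzero integer $u_2s_1s_2$, and use the divisor bound. This gives $\lesssim VS^2(1+VS^2/P)$. The same argument applies to $\nu'$. As $U,V\lesssim S^2$, we obtain
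\[
\sum_{\mathbf s}\nu(\mathbf s)\lesssim S^4(1+V^2/P),\qquad\sum_{\mathbf s}\nu'(\mathbf s)\lesssim S^4(1+U^2/P).
\]
By Cauchy's inequality the pair $d_1,d_2$ therefore contributes
\[
\lesssim S^4UV\bigl(P^{1/2}+U+UVP^{-1/2}\bigr)\approx S^8\bigl(P^{1/2}S^{-2}+V^{-1}+P^{-1/2}\bigr)
\]
to $\Sigma_2$. Summing over $d_1,d_2$, and using $U\gtrsim S$ and $V\gtrsim L$, we find
\[
\Sigma_2\lesssim\Delta^{-1/2}S^8L^2\,\mathcal E,\qquad\mathcal E=\frac1L+\frac{T^{1/2}L}{S^3}+\frac U{T^{1/2}L}.
\]
Hence \eqref{holder} is
\begin{equation}\label{case2}
\lesssim\Delta^{1/8}R\,\mathcal E^{1/4}\lesssim S^{13/7}T^{-1/2}+S^{39/28}T^{-3/8}+S^{31/14}T^{-5/8}\lesssim\Xi^{3/8}.
\end{equation}

Altogether $\mathcal S\lesssim V^{-1}+S^{-1}+x^{-1/40}+\Xi^{3/8}$. This proves \eqref{goal}, and with it Theorem~\ref{th3}. \qed

\subsubsection*{Proof of Theorem~\ref{th1}}

\newpart{5}
Now $1/10<\sigma<7/66$. We fix $\sigma'\in(1/10,\sigma)$ so close to $\sigma$ that
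\begin{equation}\label{sig}
\tfrac14-\sigma-\tfrac32\sigma'<0,\qquad\tfrac12+\sigma-6\sigma'<0,\qquad\tfrac14+2\sigma-\tfrac92\sigma'<0.
\end{equation}
This is possible because for $\sigma'=\sigma$ each inequality says $\sigma>1/10$. We first treat the sums with three long smooth variables.

\begin{prop}
Let $MN_1N_2N_3\asymp x$ and $M\ll x^{1/4-3\sigma'/2}$. Let $\alpha_m\ll x^\ve$ be supported on $m\sim M$, and let the $\omega_i$ be as in Lemma~\ref{phase}. Then
\begin{equation}\label{tri}
\sum_{mn_1n_2n_3\in I}\alpha_mf(mn_1n_2n_3)\prod_{i=1}^3\omega_i(n_i/N_i)\ll hx^{-\delta/2}.
\end{equation}
\end{prop}

\begin{proof}
By \eqref{triv} we may replace $\mathbf 1_I$ by a smooth function $\Theta$, supported in $I$, which equals $1$ except within $hx^{-\delta}$ of the endpoints and satisfies $\Theta^{(j)}\ll(x^\delta/h)^j$. For $\chi$ primitive mod $s$, Poisson's formula reads
\[
\sum_n\chi(n)g(n)=\frac{\tau(\chi)}s\sum_{l\ne0}\overline\chi(l)\widehat g(l/s).
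\]
We apply it to $n_1,n_2,n_3$. By partial integration the terms with some $|l_i|>x^{2\delta}ST/N_i$ are negligible, and we omit them. Taking the argument $z$ of $\Theta$ as a variable of integration, we transform the sum into
\[
\int\Theta(z)\sum_{s,m}\frac{\alpha_m}{ms^2}\sum_{l_1,l_2,l_3}k_{s,m}(l)\,\mathcal J\,dz,\qquad l=l_1l_2l_3.
\]
Here $\mathcal J$ is the integral of Lemma~\ref{phase}(ii) with $\lambda_i=l_iN_i/s$ and $r=z/(mN_1N_2N_3)$, and
\[
k_{s,m}(l)=\frac{\zeta_s}{s\varphi(s)}\sumstar_{\chi\bmod s}\tau(\chi)^3\overline\chi(a_sl)\chi(m).
\]
By orthogonality,
\begin{equation}\label{ms}
\frac1s\sum_{l\bmod s}|k_{s,m}(l)|^2\le1.
\end{equation}
It suffices to show that for fixed $z\in I$ the sum under the integral is $\lesssim x^{-c}$.

Since $M\le x^{1/10}$, we always have $|\lambda_1\lambda_2\lambda_3|\gg x/(MS^3)\ge x^{1/2}$. So we may assume that the $\lambda_i$ have the same sign, say positive, and the same order. Let $\mathcal T$ be the part of the sum with $l\sim L$. There
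\[
\lambda=\frac{(zl/m)^{1/3}}s\asymp F:=\frac{(xL/M)^{1/3}}S,\qquad x^{1/6}\ll F\lesssim T.
\]
With $\Delta=F/T$ we have $L\approx\Delta^3Mx^{1/2}$. By \eqref{stat3} and \eqref{ms}, trivially
\begin{equation}\label{triv3}
\mathcal T\lesssim\frac{L+S}{SF}\approx\Delta^2M+F^{-1}.
\end{equation}
The error term of \eqref{stat3} contributes $F^{-1}$ times this, which is $\lesssim x^{-1/15}$. If $L\le x^{21/50}$, then $\Delta^2M=(\Delta^3M)^{2/3}M^{1/3}\lesssim x^{-1/50}$, and \eqref{triv3} suffices. So let $L>x^{21/50}$. Then $L\ge4S^2$ and $F=o(L)$.

Mellin inversion of the $\omega_i$ in \eqref{stat3} separates $s,m$ from the $l_i$ in the amplitude. By Cauchy's inequality in $l$, with a fixed smooth $\omega\ge\mathbf 1_{[1,2]}$,
\begin{equation}\label{cs}
\mathcal T\lesssim\frac{L^{1/2}}{MS^2F}\Bigl(\sum_{s,m,s',m'}\Bigl|\sum_l\omega(l/L)\Phi(l)e\bigl(\vartheta(l/L)^{1/3}\bigr)\Bigr|\Bigr)^{1/2}+x^{-1/15},
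\end{equation}
where $\Phi=k_{s,m}\overline{k_{s',m'}}$ and $|\vartheta|\asymp F\,|s/s'-(m'/m)^{1/3}|$.

The inner sum is $O(L)$ by \eqref{ms}. Suppose $|\vartheta|\ge1$, and put $g=(s,s')$ and $P=ss'/g$. The function $\Phi$ has period $P$, and by \eqref{ms} its mean square is at most $ss'/P=g$. Hence its Fourier coefficients satisfy $\sum_{j\bmod P}|\widehat\Phi(j)|^2\le g$. By Poisson's formula the inner sum equals
\[
L\sum_{j\in\mathbb Z}\widehat\Phi(j)\int\omega(t)e\bigl(\vartheta t^{1/3}+jLt/P\bigr)\,dt.
\]
The integral is $O(|\vartheta|^{-1/2})$ for all $j$. It is $O((|j|L/P)^{-2})$ for $|j|>j_0$, where $j_0$ is a large constant multiple of $|\vartheta|P/L$, so that $j_0=o(P)$. Using Cauchy's inequality for $|j|\le j_0$, we see that the inner sum is
\[
\ll Lg^{1/2}\bigl(|\vartheta|^{-1/2}(1+j_0)^{1/2}+|\vartheta|^{-1}\bigr)\ll L(g/|\vartheta|)^{1/2}+SL^{1/2}.
\]
We apply Lemma~\ref{sums}(iii) to $s/g$, $s'/g$, $m$, $m'$, for each $g$ and each dyadic range of $|\vartheta|$. This gives
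\[
\sum_{s,m,s',m'}\min\bigl(1,(g/|\vartheta|)^{1/2}\bigr)\lesssim\sum_{g\le2S}\Bigl(\frac{SM}g+\frac{S^2M^2}{g^{3/2}F^{1/2}}\Bigr)\lesssim SM+S^2M^2F^{-1/2}.
\]
Therefore the first term of \eqref{cs} is
\begin{align*}
&\lesssim\Delta^2M\bigl((SM)^{-1/2}+F^{-1/4}+(S^2/L)^{1/4}\bigr)\\
&\lesssim(M/S)^{1/2}+(M^4/T)^{1/4}+(S^2M^3x^{-1/2})^{1/4}.
\end{align*}
By \eqref{sig} this is $\lesssim x^{-c}$.
\end{proof}

We can now show that
\begin{equation}\label{main}
\sum_{s\sim S}E^*(\Lambda;s)\ll hx^{-\delta/3}.
\end{equation}
For $n\le2x$, Heath-Brown's identity \cite{Hea} expresses $\Lambda$ as a linear combination of the convolutions $\mu_0^{*j}*1^{*(j-1)}*\log$ with $1\le j\le10$. Here $\mu_0$ is the restriction of $\mu$ to $[1,(2x)^{1/10}]$. A smooth dyadic partition of unity gives $(\log x)^{O(1)}$ sums whose variables have sizes $N_i\ge1$, with $\prod N_i\asymp x$. A variable with $N_i\gg x^{1/5}$ carries only a smooth weight, up to a factor $\log x$. We apply Lemma~\ref{comb} with $t_i=\log N_i/\log\prod_jN_j$.

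In case (a), partial summation and the second bound in \eqref{triv} show that the sum against $f$ is $\lesssim x^{1/2-\sigma'}S\approx hx^{-\sigma'}$. In case (b) Theorem~\ref{th3} applies. In case (c) three smooth variables have product $\gg x^{3/4+3\sigma'/2}$, and the Proposition applies after a dyadic subdivision of the product of the other variables. This proves \eqref{main}.

Let $Q=x^{\sigma+\delta}$. Sorting the characters mod $q$ by their conductors, we have
\[
E(q)\le\frac{E(1)}{\varphi(q)}+\sum_{1<s\mid q}\frac{\varphi(s)}{\varphi(q)}E^*(\Lambda;s)+O(\log^2x).
\]
Hence
\begin{equation}\label{cond}
\sum_{q\le Q}E(q)\ll\Bigl(E(1)+\sum_{1<s\le Q}E^*(\Lambda;s)+Q\Bigr)\log^2x.
\end{equation}
The terms with $s>x^{\sigma-\delta}$ are covered by \eqref{main}. For the others we use \eqref{prim}. The main terms cancel because $\sum_{d\mid s}\mu(s/d)=0$, and we get
\[
E^*(\Lambda;s)\le\sum_{d\mid s}\frac{\varphi(d)}{\varphi(s)}E(d)+O(\log^3x).
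\]
So these terms, together with $E(1)$, are $\ll_Ah(\log x)^{-A}$ by the theorem of Perelli, Pintz and Salerno, that is, \eqref{BV} at the level \eqref{level}. All the inequalities between exponents used above are strict and continuous in $\theta$, so $\delta$ can be chosen locally uniformly. Theorem~\ref{th1} is proved. \qed

\subsubsection*{Proof of Theorem~\ref{th2}}

\newpart{6}
Now $1/12\le\sigma\le1/10$, and $\sigma'<\sigma$ is close to $\sigma$. Put
\[
X_0=x^{1/2-\sigma'},\qquad X_1=x^{1/2+\sigma'},\qquad P=X_1/X_0.
\]
Let $\phi(n,y)=1$ if $n$ is an integer without prime factors below $y$, and $\phi(n,y)=0$ otherwise. By Buchstab's identity, the indicator function of the primes equals, on $I$,
\begin{equation}\label{buch}
\phi(n,P)-\sum_{P\le p<X_0}\phi\Bigl(\frac np,P\Bigr)-\sum_{X_0\le p<\sqrt{2x}}\phi\Bigl(\frac np,p\Bigr)+\sum_{P\le p'<p<X_0}\phi\Bigl(\frac n{pp'},p'\Bigr).
\end{equation}
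Let $b(n)\ge0$ be the part of the last sum with $pp'\notin[X_0,X_1]$. Let $\rho(n)$ be \eqref{buch} minus $b(n)$. Then $\rho$ is a minorant of the primes, supported on integers without prime factors below $P>x^{\sigma+\delta}$.

We claim that
\begin{equation}\label{rho}
\sum_{1<s\le x^{\sigma+\delta}}E^*(\rho;s)\ll hx^{-\delta/3}.
\end{equation}
First let $s>x^{\sigma-\delta}$. In the first two terms of \eqref{buch} we expand $\phi$ as a sum of $\mu(d)$ over the divisors $d$ composed of primes below $P$. The terms with $d<X_0$, respectively $pd<X_0$, are handled by the second bound in \eqref{triv}. In the other terms we multiply in the prime factors of $d$ in decreasing order, until the product $m$ (including $p$) first reaches $X_0$. Then $m<X_1$, and summing over the rest of $d$ leaves $\phi(n/m,p(m))$, where $p(m)$ is the least prime factor of $m$.

Thus all remaining terms of $\rho$ have the form $\sum_{X_0\le m\le X_1}\alpha_m\phi(n/m,p(m))$ with bounded $\alpha_m$. Perron's formula removes the inequality between $p(m)$ and the least prime factor of $n/m$ at the cost of a logarithm, and Theorem~\ref{th3} applies.

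Next let $1<s\le x^{\sigma-\delta}$. On GRH, for $\chi$ primitive mod $s$ and $y,|t|\le x^{O(1)}$,
\begin{equation}\label{grh}
\sum_{p\sim y}\chi(p)p^{it}\ll y^{1/2}x^\ve.
\end{equation}
The function $b$ counts products of at most six primes subject to boundedly many inequalities. Removing these inequalities and the condition $n\in I$ by Perron's formula, we get $E^*(\rho;s)\ll x^{1/2+\ve}$. This proves \eqref{rho}.

As in \eqref{cond}, it follows that
\begin{equation}\label{rhoBV}
\sum_{q\le x^{\sigma+\delta}}\max_{(a,q)=1}\Bigl|\sum_{\substack{n\in I\\n\equiv a\ (q)}}\rho(n)-\frac1{\varphi(q)}\sum_{n\in I}\rho(n)\Bigr|\ll hx^{-\delta/4}.
\end{equation}
For $\chi=1$ the bound \eqref{grh} holds after subtracting $\int_y^{2y}u^{it}\,du/\log u$. Since $\theta>1/2$, the same application of Perron's formula lets us replace the sums over primes by integrals. In the usual way (cf.\ \cite{Har}, Chapter~1) this gives
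\[
\sum_{n\in I}\rho(n)=(1-C(\sigma')+o(1))\frac h{\log x},\qquad C(\sigma')=\iint\omega_B\Bigl(\frac{1-t_1-t_2}{t_2}\Bigr)\frac{dt_1\,dt_2}{t_1t_2^2}.
\]
The integral is over the region
\[
2\sigma'\le t_2<t_1<\tfrac12-\sigma',\qquad t_1+2t_2\le1,\qquad|t_1+t_2-\tfrac12|>\sigma'.
\]
Here $\omega_B$ is Buchstab's function, so $\omega_B(u)=1/u$ on $[1,2]$ and $\omega_B(u)\le0.57$ for $u\ge2$.

The function $C(\sigma')$ is continuous and decreasing. For $\sigma'=1/12$ the region has two parts. The part with $t_1+t_2<5/12$ has area $1/576$, and there the integrand is at most $0.57\cdot216$. The other part is the quadrilateral with vertices
\[
(\tfrac5{12},\tfrac16),\quad(\tfrac7{24},\tfrac7{24}),\quad(\tfrac13,\tfrac13),\quad(\tfrac5{12},\tfrac7{24}),
\]
and has area $1/96$. There the integrand is at most the larger of $1/(t_1t_2(1-t_1-t_2))$ and $0.57/(t_1t_2^2)$. Both functions are convex and are below $50$ at the vertices. Hence
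\[
C(1/12)\le\frac{0.57\cdot216}{576}+\frac{50}{96}<0.74,
\]
and so $C(\sigma')<0.74$ if $\sigma'$ is close enough to $\sigma$. Together with \eqref{rhoBV}, this proves Theorem~\ref{th2}. \qed

\end{document}
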